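\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ex}{\textup{ex}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{The Tur\'an number of the 8-cycle in the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a graph $H$, let $\ex(Q_n,H)$ be the largest number of edges in an $H$-free subgraph of the $n$-dimensional hypercube. Chung proved in 1992 that $\ex(Q_n,C_8)=O(n^{3/4}2^n)$, whereas the local lemma gives a lower bound of only $\Omega(n^{4/7}2^n)$. We show that Chung's bound is tight:
$$(\tfrac14-o(1))\,n^{3/4}2^n\le \ex(Q_n,C_8)\le(\tfrac12+o(1))\,n^{3/4}2^n.$$
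The construction is explicit. It adapts the sums of labels which Ellis and King used to build daisy-free hypergraphs, and it turns a $C_4$-free graph with an edge between any two parts of a vertex partition into an edge-colouring of the hypercube. The same method shows that the Tur\'an number in $Q_n$ of the $1$-subdivision of $K_{s,t}$ is $2^n\sqrt{\ex(n,K_{s,t})}$ up to a logarithmic factor, and it improves the lower bounds for $C_{12}$ and $C_{14}$ by powers of $n$.
\end{abstract}
\maketitle

\section{Introduction}
The {\em hypercube} $Q_n$ is the graph whose vertices are the subsets of an $n$-element set, with two sets adjacent if their symmetric difference is a single element. This element is the {\em direction} of the edge. There are $n2^{n-1}$ edges. For a graph $H$, we write $\ex(Q_n,H)$ for the largest number of edges in an $H$-free subgraph of $Q_n$, and $\ex(n,H)$ for the ordinary Tur\'an number.

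The study of $\ex(Q_n,C_{2\ell})$ was begun by Erd\H{o}s \cite{Erdos}, and it is now known for which cycles this quantity has order $n2^n$. For $C_4$, one takes the edges between alternate pairs of consecutive layers. For $C_6$, constructions were given by Chung \cite{Chung} and Conder \cite{Conder}. The case of $C_{10}$ was settled by Grebennikov and Marciano \cite{GM}, using the daisy-free hypergraphs of Ellis, Ivan and Leader \cite{EIL}. Every other even cycle has Tur\'an number $o(n2^n)$. For lengths $4k+2\ge14$ this is due to F\"uredi and \"Ozkahya \cite{FO} (see \cite{Conlon,Axenovich,Tomon} for other proofs and further bounds), and for the remaining lengths it follows from a theorem of Chung \cite{Chung}.

\begin{theorem}[Chung]\label{thm:chung}
For each $k\ge2$, we have $\ex(Q_n,C_{4k})=O(n^{\frac12+\frac1{2k}}2^n)$.
\end{theorem}

In the other direction, each edge of $Q_n$ lies in $O(n^{\ell-1})$ cycles of length $2\ell$, so the local lemma, applied to a random edge-colouring, gives
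\begin{equation}\label{eq:lll}
\ex(Q_n,C_{2\ell})=\Omega\big(n^{\frac12+\frac1{4\ell-2}}2^n\big);
\end{equation}
see Conlon \cite{Conlon}. We know of no better lower bound for any cycle whose Tur\'an number is $o(n2^n)$, and in particular the order of magnitude does not seem to be known for any such cycle. The first case is the following, where the exponent of $n$ lies between $4/7$ and $3/4$ by the bounds above.

\begin{problem}\label{prob}
What is the order of magnitude of $\ex(Q_n,C_8)$?
\end{problem}

In this paper we solve Problem \ref{prob}, together with the corresponding Ramsey problem. (That every colouring of a large hypercube with boundedly many colours contains a monochromatic $C_8$ follows from Theorem \ref{thm:chung}; see \cite{ARSV} for other cycles.)

\begin{theorem}\label{thm:main}
We have
$$(\tfrac14-o(1))\,n^{3/4}2^n\le \ex(Q_n,C_8)\le(\tfrac12+o(1))\,n^{3/4}2^n.$$
Furthermore, the least number of colours in an edge-colouring of $Q_n$ with no monochromatic $C_8$ is between $(1-o(1))n^{1/4}$ and $(2+o(1))n^{1/4}$.
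\end{theorem}

Let $K'_{s,t}$ be the graph obtained from $K_{s,t}$ by subdividing each edge once, so that $K'_{2,2}=C_8$. Our second result says that, up to a logarithmic factor, the Tur\'an problem for $K'_{s,t}$ in the hypercube is equivalent to the Zarankiewicz problem.

\begin{theorem}\label{thm:sub}
For all $t\ge s\ge2$ there exist $c,C>0$ such that, for all sufficiently large $n$,
$$\frac{c}{\log n}\,2^n\sqrt{\ex(n,K_{s,t})}\le \ex(Q_n,K'_{s,t})\le C\,2^n\sqrt{\ex(n,K_{s,t})}.$$
\end{theorem}

If $t>(s-1)!$ then $\ex(n,K_{s,t})=\Theta(n^{2-1/s})$ by \cite{KST,ARS}, and so $\ex(Q_n,K'_{s,t})=n^{1-\frac1{2s}+o(1)}2^n$. In both theorems, what is new is the construction. The upper bounds on the Tur\'an numbers come from Chung's counting argument, and are also covered, up to the constants, by the general theorem of Conlon \cite{Conlon}.

Our starting point is the construction of daisy-free hypergraphs by Ellis and King \cite{EK}, which is itself related to the constant weight codes of Graham and Sloane \cite{GS}. Ellis and King label the vertices by elements of a cyclic group, and keep a set only if its labels sum to an element of a suitable set $R$, such as a Sidon set. The elements common to all the sets of a forbidden configuration merely translate $R$. One condition on $R$ therefore excludes every copy of the configuration, and averaging over translates gives the density.

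We apply this idea to the edges of the hypercube. Each element receives a vector of labels, and the direction of an edge decides which coordinate of these vectors is summed. The role of the Sidon set is played by the following object, studied by Axenovich and Martin \cite{AM}.

\begin{definition}\label{def:split}
An {\em $(m,k)$-graph} is a graph whose vertex set is partitioned into $m$ parts, each of size at most $k$, in such a way that there is an edge between any two distinct parts.
\end{definition}

The elements common to the vertices of a cycle will translate each part of an $(m,k)$-graph separately. This does not change the graph up to isomorphism, and leads to the main step of the paper.

\begin{theorem}\label{thm:transfer}
Let $t\ge s\ge2$, and suppose that there is a $K_{s,t}$-free $(m,k)$-graph. Then for every $n\le mk$, the edges of $Q_n$ can be coloured with $2k$ colours so that there is no monochromatic $K'_{s,t}$.
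\end{theorem}

We will apply it to the following graphs.

\begin{theorem}\label{thm:splits}
\
\begin{enumerate}
\item[(i)] For each odd prime $p$, there is a $C_4$-free $(p^3,p)$-graph.
\item[(ii)] For fixed $t\ge s\ge2$ and all sufficiently large $n$, there is a $K_{s,t}$-free $(m,k)$-graph with $mk\ge n$ and $k=O\big(n\log n/\sqrt{\ex(n,K_{s,t})}\big)$.
\end{enumerate}
\end{theorem}

We claim no novelty for Theorem \ref{thm:splits}. Axenovich and Martin \cite{AM} found $C_4$-free $(m,O(m^{1/3}))$-graphs, and Taranchuk and Timmons \cite{TT} obtained the sharp constant by partitioning a unitary polarity graph; part (i) is essentially their construction. Part (ii) is a variant of a random partition argument from \cite{AM}. We give short proofs of both, to keep the paper self-contained.

For longer cycles we do not match the known upper bounds. However, a random version of the construction improves on \eqref{eq:lll} in the next two open cases.

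\begin{theorem}\label{thm:long}
For $\ell\in\{6,7\}$, the hypercube $Q_n$ has a subgraph with $\Omega(n^{\frac12+\frac1{2\ell-2}}2^n)$ edges and no cycle of length at most $2\ell$. In particular,
$$\ex(Q_n,C_{12})=\Omega(n^{3/5}2^n)\qquad\text{and}\qquad \ex(Q_n,C_{14})=\Omega(n^{7/12}2^n).$$
\end{theorem}

The exponents given by \eqref{eq:lll} are $6/11$ and $7/13$ respectively. It would be interesting to know whether Chung's exponent $2/3$ is the truth for $C_{12}$, and also to find the correct constant in Theorem \ref{thm:main}.

The paper is organised as follows. In Section \ref{sec:main} we prove Theorem \ref{thm:transfer}, and deduce Theorems \ref{thm:main} and \ref{thm:sub} with the help of Theorem \ref{thm:splits}, which is proved in Section \ref{sec:splits}. Section \ref{sec:long} contains the proof of Theorem \ref{thm:long}. Throughout, $[m]=\{1,\dots,m\}$, $\Z_k=\Z/k\Z$, and logarithms are natural. We write $S+x$ for $S\cup\{x\}$ when $x\notin S$, and $S-x$ for $S\setminus\{x\}$ when $x\in S$.

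\section{The Proofs of Theorems \ref{thm:main} and \ref{thm:sub}}\label{sec:main}

Let $V$ be the ground set of $Q_n$, and let $G$ be a subgraph of $Q_n$. For $Z\subset V$, the {\em link} $L_G(Z)$ is the graph on $V$ in which distinct elements $x,y$ are adjacent if $Z\sd\{x,y\}$ is joined in $G$ to both $Z\sd\{x\}$ and $Z\sd\{y\}$. We first recall Chung's argument.

\begin{lemma}\label{lem:upper}
We have $\ex(Q_n,K'_{s,t})\le\big(1+\sqrt{2\,\ex(n,K_{s,t})}\big)2^{n-1}$.
\end{lemma}
\begin{proof}
Let $G$ be a spanning $K'_{s,t}$-free subgraph of $Q_n$, with average degree $d$. A copy of $K_{s,t}$ in $L_G(Z)$ would give a copy of $K'_{s,t}$ in $G$, formed by the sets $Z\sd\{x\}$ for its vertices $x$ and the sets $Z\sd\{x,y\}$ for its edges $xy$. So every link is $K_{s,t}$-free. A pair of edges of $G$ at a vertex $Y$, with directions $x$ and $y$, corresponds to the edge $xy$ of $L_G(Y\sd\{x,y\})$, and this correspondence is a bijection. By convexity,
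$$2^n\binom d2\le\sum_{Y}\binom{\deg_G(Y)}2=\sum_Z e(L_G(Z))\le 2^n\,\ex(n,K_{s,t}).$$
Hence $d\le1+\sqrt{2\,\ex(n,K_{s,t})}$, and $G$ has $d2^{n-1}$ edges.
\end{proof}

Between two consecutive layers, every copy of $K'_{s,t}$ comes from a link.

\begin{lemma}\label{lem:rigid}
Let $t\ge s\ge2$, and let $G$ be a subgraph of $Q_n$ all of whose vertices have size $r$ or $r+1$. If $G$ contains $K'_{s,t}$, then for some $Z\subset V$ the link $L_G(Z)$ contains a copy of $K_{s,t}$ whose vertex set is either contained in $Z$ or disjoint from $Z$.
\end{lemma}
\begin{proof}
Let $A_1,\dots,A_s$ and $B_1,\dots,B_t$ be the vertices of the copy of $K'_{s,t}$ that correspond to the two sides of $K_{s,t}$. Any two of them are joined in $G$ by a path of even length, so they all have the same size. The statement is invariant under replacing every set by its complement, so we may assume that this size is $r$. The vertex subdividing $A_iB_j$ is then $A_i\cup B_j$. Thus $|A_i\sd B_j|=2$ for all $i,j$, and the $st$ sets $A_i\cup B_j$ are distinct. In particular, $|A_i\sd A_{i'}|\in\{2,4\}$ whenever $i\ne i'$.

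Suppose first that the value $4$ occurs, say $A_1=T+w+x$ and $A_2=T+y+z$ with $w,x,y,z$ distinct. Each $B_j$ consists of $T$, one of $w,x$, and one of $y,z$. The first of these choices determines $A_2\cup B_j$, and the second determines $A_1\cup B_j$, so different sets $B_j$ differ in both choices. It follows that $t=2$, and hence $s=2$. We may assume that $B_1=T+w+y$ and $B_2=T+x+z$. With $Z=T+w+x+y+z$, our copy of $K'_{2,2}$ is the cycle
$$Z-y-z,\quad Z-z,\quad Z-z-x,\quad Z-x,\quad Z-x-w,\quad Z-w,\quad Z-w-y,\quad Z-y.$$
So $y,z,x,w$ form a $4$-cycle in $L_G(Z)$, and they all lie in $Z$.

Now suppose that $|A_i\sd A_{i'}|=2$ for all $i\ne i'$. Fix such a pair, and write $A_i=T+x$ and $A_{i'}=T+x'$. If some $B_j$ omitted an element $z$ of $T$, then it would equal $T-z+x+x'$, and we would have $A_i\cup B_j=T+x+x'=A_{i'}\cup B_j$, which is impossible. So every $B_j$ contains $T$, and therefore $T=B_1\cap B_2$. This set, which we call $Z$, does not depend on the pair $i,i'$. Hence there are distinct elements $x_1,\dots,x_s,y_1,\dots,y_t$ outside $Z$ with $A_i=Z+x_i$ and $B_j=Z+y_j$. They span a copy of $K_{s,t}$ in $L_G(Z)$.
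\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $\Gamma$ be a $K_{s,t}$-free $(m,k)$-graph. After adding isolated vertices and deleting edges, we may assume that its parts are the sets $\{a\}\times\Z_k$ for $a\in[m]$, and that there is exactly one edge between any two distinct parts. Define $M:[m]^2\to\Z_k$ by setting $M(a,a)=0$ and requiring that, for $a\ne b$,
\begin{equation}\label{eq:M}
\text{the edge between parts $a$ and $b$ joins $(a,M(b,a))$ to $(b,M(a,b))$.}
\end{equation}

Since $n\le mk$, we may take the ground set $V$ of $Q_n$ to be a subset of $[m]\times\Z_k$. We call $a$ the {\em type} of the element $(a,v)$, and also of any edge of $Q_n$ with this direction. For $S\subset V$ and $a\in[m]$, put
$$\sigma_a(S)=\sum_{(b,w)\in S}M(b,a)\in\Z_k.$$
Give the edge from $S$ to $S+(a,v)$ the colour
\begin{equation}\label{eq:colour}
\big(\,|S|\bmod 2,\ \ v+\sigma_a(S)\,\big)\in\Z_2\times\Z_k.
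\end{equation}
Let $G$ be the graph formed by the edges of colour $(\epsilon,\lambda)$. Every edge of $G$ joins a set whose size has parity $\epsilon$ to a larger set, so each component of $G$ lies within two consecutive layers. Since $M(a,a)=0$, the function $\sigma_a$ takes the same value at both ends of an edge of type $a$. Consequently,
\begin{equation}\label{eq:key}
\text{if an edge of $G$ at the vertex $Y$ has direction $(a,v)$, then } v=\lambda-\sigma_a(Y).
\end{equation}
In particular, two edges of $G$ with a common endpoint have different types.

By Lemma \ref{lem:rigid}, applied to the components of $G$, it suffices to show that for each $Z\subset V$, the subgraphs of $L_G(Z)$ induced by $V\setminus Z$ and by $Z$ both embed in $\Gamma$. Let $x=(a,v)$ and $y=(b,w)$ be adjacent in $L_G(Z)$. Then $G$ has edges with directions $x$ and $y$ at the vertex $Z\sd\{x,y\}$, so $a\ne b$.

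Suppose that $x,y\notin Z$. Then $G$ has an edge with direction $y$ at $Z+x$, and an edge with direction $x$ at $Z+y$. By \eqref{eq:key},
$$w=\lambda-\sigma_b(Z)-M(a,b)\qquad\text{and}\qquad v=\lambda-\sigma_a(Z)-M(b,a).$$
Hence the injection
$$\varphi_Z(c,u)=(c,\ \lambda-\sigma_c(Z)-u)$$
sends $x$ to $(a,M(b,a))$ and $y$ to $(b,M(a,b))$. These vertices are adjacent in $\Gamma$, by \eqref{eq:M}.

Suppose instead that $x,y\in Z$. Applying \eqref{eq:key} at $Z-x$ and at $Z-y$ gives
$$w=\lambda-\sigma_b(Z)+M(a,b)\qquad\text{and}\qquad v=\lambda-\sigma_a(Z)+M(b,a).$$
This time the injection
$$\psi_Z(c,u)=(c,\ u+\sigma_c(Z)-\lambda)$$
sends $x$ to $(a,M(b,a))$ and $y$ to $(b,M(a,b))$. As $\varphi_Z$ and $\psi_Z$ do not depend on $x$ and $y$, they are the required embeddings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p$ be the least odd prime with $p^4\ge n$, so that $p=(1+o(1))n^{1/4}$ by the prime number theorem. By Theorems \ref{thm:splits}(i) and \ref{thm:transfer}, the edges of $Q_n$ can be coloured with $2p$ colours with no monochromatic $C_8$. The largest colour class has at least
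$$\frac{n2^{n-1}}{2p}=(\tfrac14-o(1))\,n^{3/4}2^n$$
edges. On the other hand, $\ex(n,C_4)\le(\frac12+o(1))n^{3/2}$ by \cite{KST}, so Lemma \ref{lem:upper} gives $\ex(Q_n,C_8)\le(\frac12+o(1))n^{3/4}2^n$. Dividing $n2^{n-1}$ by this bound shows that at least $(1-o(1))n^{1/4}$ colours are necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
The upper bound follows from Lemma \ref{lem:upper}. For the lower bound, apply Theorem \ref{thm:transfer} to the graph of Theorem \ref{thm:splits}(ii). Some colour class has at least $n2^{n-1}/(2k)=\Omega\big(2^n\sqrt{\ex(n,K_{s,t})}/\log n\big)$ edges.
\end{proof}

\section{Constructions of $(m,k)$-graphs}\label{sec:splits}

\subsection{Proof of Theorem \ref{thm:splits}(i)}
\begin{proof}
Fix a non-square $\theta\in\F_p$, and define a bilinear form on $\F_p^2$ by
$$\beta(x,y)=(x_1y_1-\theta x_2y_2)+(x_1y_2-x_2y_1).$$
We claim that
\begin{equation}\label{eq:beta}
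\beta(x,y)=\beta(y,x)=0\quad\Longrightarrow\quad x=0\ \text{ or }\ y=0.
\end{equation}
Indeed, the first bracket is symmetric and the second is antisymmetric, so both vanish, as $p$ is odd. If $x\ne0$, the second bracket gives $y=cx$ for some $c\in\F_p$. The first then gives $c(x_1^2-\theta x_2^2)=0$, whence $c=0$.

Let $\Gamma$ have vertex set $\F_p^2\times\F_p\times\F_p$, with distinct vertices $(x,u,v)$ and $(x',u',v')$ adjacent if
\begin{equation}\label{eq:gamma}
u+v'=\beta(x,x')\qquad\text{and}\qquad u'+v=\beta(x',x).
\end{equation}
Partition the vertices according to the value of $(x,u)$. This gives $p^3$ parts of size $p$. For any two distinct parts, \eqref{eq:gamma} can be solved for $v$ and $v'$, so $\Gamma$ is a $(p^3,p)$-graph.

Suppose that $ABCD$ is a $4$-cycle in $\Gamma$, and write $A=(x_A,u_A,v_A)$, and so on. Taking the alternating sum of each equation in \eqref{eq:gamma} over the pairs $(A,B)$, $(A,D)$, $(C,D)$, $(C,B)$, we obtain
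$$\beta(x_A-x_C,\,x_B-x_D)=0=\beta(x_B-x_D,\,x_A-x_C).$$
By \eqref{eq:beta} and symmetry, we may assume that $x_A=x_C$. But by \eqref{eq:gamma}, a neighbour of $B$ is determined by its first coordinate. So $A=C$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:splits}(ii)}
\begin{proof}
Let $H_0$ be a $K_{s,t}$-free graph with $n$ vertices and $e=\ex(n,K_{s,t})$ edges. Then $e\ge n$ for large $n$, and $e=o(n^2)$ by \cite{KST}. Put $\Delta=\lceil2e/n\rceil$. Replace each vertex of degree $d$ by $\lceil d/\Delta\rceil$ new vertices, sharing its edges among them so that each receives at most $\Delta$. The resulting graph $H$ has $e$ edges and at most $2n$ vertices. Two vertices of $H$ that come from the same vertex of $H_0$ are not adjacent and have no common neighbour. Since $K_{s,t}$ has diameter two, a copy of it in $H$ would give a copy in $H_0$. So $H$ is $K_{s,t}$-free.

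Let $m=\lceil2\sqrt e\,\rceil$, and note that $\Delta=o(m)$ and $m=o(n)$. Assign the vertices of $H$ to $m$ parts, independently and uniformly at random. Fix distinct parts $a$ and $b$. For each of the $2e$ ordered pairs $(x,y)$ of adjacent vertices, consider the event that $x$ is in part $a$ and $y$ is in part $b$. The probabilities of these events sum to $\mu=2e/m^2=\frac12-o(1)$.

Two events involving disjoint edges are independent. Two other distinct events can occur together only if they have the same $x$ or the same $y$. There are at most $2e\Delta$ such pairs of events, and each occurs with probability $m^{-3}$. By the Bonferroni inequality, the probability that there is an edge between parts $a$ and $b$ is at least
$$\mu-\frac{\mu^2}2-\frac{2e\Delta}{m^3}=\frac38-o(1)\ge\frac15.$$

Now take the disjoint union of $L=\lceil20\log n\rceil$ copies of $H$, with all vertices assigned to the $m$ parts independently and uniformly. This graph is $K_{s,t}$-free. The probability that some two parts have no edge between them is at most $m^2(4/5)^L\le m^2n^{-4}=o(1)$. The size of each part is binomial with mean at most $2nL/m$. By the Chernoff bound, the probability that some part has size greater than $k=\lceil4nL/m\rceil$ is at most $m\exp(-2nL/(3m))=o(1)$. So there is a $K_{s,t}$-free $(m,k)$-graph. Finally, $mk\ge n$ and $k=O(n\log n/\sqrt e)$.
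\end{proof}

\section{The Proof of Theorem \ref{thm:long}}\label{sec:long}

Two consecutive layers contain cycles of length $12$ and $14$ that do not come from links, so we work directly with the function $M$. Fix $\ell\in\{6,7\}$, and put $K=(2\ell+1)^{\ell^2}$ and $\eta=1/(8\ell^3K)$.

\begin{lemma}\label{lem:generic}
Let $q$ be a sufficiently large prime, and let $m=\lfloor\eta q^{\ell/(\ell-2)}\rfloor$. There is a function $M:[m]^2\to\Z_q$, with $M(a,a)=0$ for all $a$, that has the following property. For every $D\subset[m]$ with $2\le|D|\le\ell$, and every choice of non-zero vectors $\delta^a\in\{-\ell,\dots,\ell\}^{D\setminus\{a\}}$ for $a\in D$, at least one of the equations
\begin{equation}\label{eq:system}
\sum_{b\in D\setminus\{a\}}\delta^a_b\,M(b,a)=0\qquad(a\in D)
\end{equation}
fails.
\end{lemma}
\begin{proof}
We use the following form of the Lov\'asz local lemma (see \cite[Chapter 19]{MR}). Suppose that each of finitely many events has probability at most $1/8$, and is mutually independent of all the others except for a collection whose probabilities sum to at most $1/4$. Then with positive probability none of the events occurs.

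Choose the values $M(b,a)$ with $b\ne a$ independently and uniformly. For each $D$ and each choice of the vectors $\delta^a$, consider the event that all of \eqref{eq:system} holds. There are at most $K$ events for each $D$. As $q>\ell$, each equation is non-trivial, and different equations involve disjoint sets of variables, so the event has probability $q^{-|D|}$. It is mutually independent of all the events whose sets $D'$ satisfy $|D\cap D'|\le1$. The probabilities of the remaining events sum to at most
$$\ell^2K\sum_{r=2}^{\ell}m^{r-2}q^{-r}\le\ell^2K\sum_{r=2}^{\ell}\eta^{r-2}q^{\frac{2(r-\ell)}{\ell-2}}\le\ell^2K(q^{-2}+\ell\eta)\le\frac14,$$
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
Let $n$ be large, and let $q$ be the least prime for which $mq\ge n$, with $m$ as in Lemma \ref{lem:generic}. By Bertrand's postulate, $q=O(n^{(\ell-2)/(2\ell-2)})$. Take the ground set $V$ to be a subset of $[m]\times\Z_q$, and colour the edges of $Q_n$ by \eqref{eq:colour}, using the function $M$ from the lemma.

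We refine this colouring by a parity condition of the kind used against hexagons in \cite{Chung,Conder}. The {\em profile} of $S\subset V$ is the vector $\pi(S)\in\Z^m$ whose $a$th entry is the number of elements of $S$ of type $a$. To the colour of the edge from $S$ to $S+(a,v)$, append the third coordinate
$$\sum_{b<a}\pi(S)_b\bmod2.$$
There are now $4q$ colours, so some colour class $G$ has at least $n2^{n-1}/(4q)=\Omega(n^{\ell/(2\ell-2)}2^n)$ edges. As before, each component of $G$ lies within two consecutive layers, so we may speak of its {\em lower} and {\em upper} vertices. Also \eqref{eq:key} holds, so two edges of $G$ with a common endpoint have different types.

\begin{claim}\label{claim}
Consider a walk in $G$ of length $2$, $4$ or $6$, which starts at a lower vertex and in which consecutive edges are distinct. Then its two ends have different profiles.
\end{claim}
\begin{proof}[Proof of Claim]
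The walk alternately adds and removes elements. Let their types be $a_1,b_1,a_2,b_2,\dots$ in order, so that consecutive terms are different. If the two ends have the same profile, then the $a_i$ and the $b_i$ form the same multiset. For length $2$ or $4$ this is impossible, since $b_1$ differs from every $a_i$.

For length $6$, we must have $b_1=a_3$ and $b_2=a_1$, and hence $b_3=a_2$. Moreover $a_1,a_2,a_3$ are distinct. Write $e_a$ for the $a$th unit vector, and $\pi_0$ for the profile of the first vertex. The four lower vertices of the walk have profiles
$$\pi_0,\qquad \pi_0+e_{a_1}-e_{a_3},\qquad \pi_0+e_{a_2}-e_{a_3},\qquad \pi_0.$$
Each of the three types occurs on two edges, and the profiles of the lower ends of these two edges differ by $\pm(e_b-e_c)$, where $b$ and $c$ are the other two types. Take the type that is the median of $a_1,a_2,a_3$. Its two edges differ in the third coordinate of their colours, a contradiction.
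\end{proof}

Suppose that $G$ contains a cycle $C$ of length at most $2\ell\le14$. Any two distinct lower vertices of $C$ are joined along $C$ by a path of even length at most $6$, so they have different profiles, by Claim \ref{claim}. Let $D$ be the set of types of the edges of $C$. Every direction occurs on $C$ an even number of times, so $2\le|D|\le\ell$.

For each $a\in D$, choose two edges of $C$ with the same direction $(a,v)$, and let $S\ne S'$ be their lower ends. The vector $\delta=\pi(S)-\pi(S')$ is non-zero and supported on $D$, and its entries are at most $\ell$ in absolute value. They sum to zero, because $|S|=|S'|$. Hence the restriction $\delta^a$ of $\delta$ to $D\setminus\{a\}$ is non-zero. By \eqref{eq:key},
$$\sum_{b\in D\setminus\{a\}}\delta^a_b\,M(b,a)=\sigma_a(S)-\sigma_a(S')=0.$$
This holds for every $a\in D$, contrary to the choice of $M$.
\end{proof}

\begin{rem}
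The proof of Claim \ref{claim} uses nothing about $M$ except that $M(a,a)=0$. Appending the same third coordinate to the colouring in Theorem \ref{thm:main} therefore removes all monochromatic $6$-cycles, and there are no monochromatic $4$-cycles. So $Q_n$ has a subgraph of girth at least $10$ with $(\frac18-o(1))n^{3/4}2^n$ edges, which is best possible up to the constant factor. The restriction $\ell\le7$ in Theorem \ref{thm:long} is what ensures that the lower vertices of a cycle have distinct profiles. We do not know whether the conclusion of that theorem holds for all $\ell$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ARSV} N. Alon, R. Radoi\v{c}i\'c, B. Sudakov and J. Vondr\'ak, A Ramsey-type result for the hypercube, {\em J. Graph Theory} 53 (2006), 196--208.

\bibitem{ARS} N. Alon, L. R\'onyai and T. Szab\'o, Norm-graphs: variations and applications, {\em J. Combin. Theory Ser. B} 76 (1999), 280--290.

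\bibitem{Axenovich} M. Axenovich, Extremal numbers for cycles in a hypercube, {\em Discrete Appl. Math.} 341 (2023).

\bibitem{AM} M. Axenovich and R. R. Martin, Splits with forbidden subgraphs, {\em Discrete Math.} 345 (2022).

\bibitem{Chung} F. R. K. Chung, Subgraphs of a hypercube containing no small even cycles, {\em J. Graph Theory} 16 (1992), 273--286.

\bibitem{Conder} M. Conder, Hexagon-free subgraphs of hypercubes, {\em J. Graph Theory} 17 (1993), 477--479.

\bibitem{Conlon} D. Conlon, An extremal theorem in the hypercube, {\em Electron. J. Combin.} 17 (2010), R111.

\bibitem{EIL} D. Ellis, M.-R. Ivan and I. Leader, Tur\'an densities for daisies and hypercubes, {\em Bull. London Math. Soc.} 56 (2024); arXiv:2401.16289.

\bibitem{EK} D. Ellis and D. King, Lower bounds for the Tur\'an densities of daisies, {\em Electron. J. Combin.} 30 (2023).

\bibitem{Erdos} P. Erd\H{o}s, On some problems in graph theory, combinatorial analysis and combinatorial number theory, in {\em Graph Theory and Combinatorics (Cambridge, 1983)}, Academic Press, 1984, 1--17.

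\bibitem{FO} Z. F\"uredi and L. \"Ozkahya, On even-cycle-free subgraphs of the hypercube, {\em J. Combin. Theory Ser. A} 118 (2011), 1816--1819.

\bibitem{GS} R. L. Graham and N. J. A. Sloane, Lower bounds for constant weight codes, {\em IEEE Trans. Inform. Theory} 26 (1980), 37--43.

\bibitem{GM} A. Grebennikov and J. P. Marciano, $C_{10}$ has positive Tur\'an density in the hypercube, {\em J. Graph Theory} 109 (2025).

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, {\em Colloq. Math.} 3 (1954), 50--57.

\bibitem{MR} M. Molloy and B. Reed, {\em Graph Colouring and the Probabilistic Method}, Springer, 2002.

\bibitem{TT} V. Taranchuk and C. Timmons, Achromatic colorings of polarity graphs, {\em Finite Fields Appl.} (2024).

\bibitem{Tomon} I. Tomon, Robust (rainbow) subdivisions and simplicial cycles, {\em Adv. Comb.} (2024).

\end{thebibliography}

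\end{document}
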